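\documentclass[reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\ov}{\overline}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Reduction of Pfaff Equations and Symmetric Forms]{Global Reduction of Singularities of Pfaff Equations and Symmetric Differential Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a global reduction of singularities for finite families of rational symmetric differential forms, in characteristic zero and in every dimension. All the members of the family become log canonical on a single smooth proper orbifold. No integrability is assumed, so the result applies to arbitrary Pfaff equations, as well as to codimension one foliations and webs. The model is a tower of families of marked rational curves, and the markings are found by a compactness argument in valued differential fields.
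\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper gives a global reduction of singularities for Pfaff equations, integrable or not, on varieties of arbitrary dimension. The natural generality for the proof is that of symmetric differential forms.

Let $k$ be an algebraically closed field of characteristic zero. A \emph{symmetric form of degree $m\geq0$} of a function field $K/k$ is a nonzero element $\omega\in\Sym^m\Omega_{K/k}$. An \emph{orbifold pair} $(Y,D)$ is a smooth proper Deligne--Mumford stack $Y$, with trivial generic stabilizer and projective coarse space, together with a simple normal crossings divisor $D$.

In a small \'etale chart of $Y$, write $\omega=f\omega_0$, where $\omega_0$ is a section of $\Sym^m\Omega_Y(\log D)$ with no zeros in codimension one. Let $G$ be a prime divisor in a birational model of the chart. Denote by $A(G)$ its log discrepancy with respect to $(Y,D)$, and by $\ord_G\omega_0$ the order of $\omega_0$ as a section of $\Sym^m\Omega(\log G)$. We say that $\omega$ is \emph{log canonical} on $(Y,D)$ if, in every chart,
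\begin{equation}\label{eq:lc}
\ord_G\omega_0\leq m\,A(G)\qquad\text{for every }G.
\end{equation}

\begin{theorem}\label{teo:main}
Let $X$ be a projective variety over $k$, let $K'$ be a finite extension of $k(X)$ and let $\omega_1,\ldots,\omega_s$ be symmetric forms of $K'$. There are an orbifold pair $(Y,D)$ and a birational morphism $Y\to X$ such that:
\begin{itemize}
\item[a)] the normalization $Y'$ of $Y$ in $K'$ is \'etale over $Y$;
\item[b)] every $\omega_i$ is log canonical on $(Y',D')$, where $D'$ is the preimage of $D$.
\end{itemize}
\end{theorem}

For $m=1$, the number $A(G)-\ord_G\omega_0$ is the log discrepancy of the distribution $\ker\omega$, with the non-invariant part of $D$ as boundary; see \cite[\S2.6]{BS}. Thus, for foliations, \eqref{eq:lc} is the usual condition of the Minimal Model Program. On a surface it implies that the singular points are elementary \cite{MP}. Taking $K'=k(X)$, or a splitting field of a web, we obtain the following.

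\begin{corollary}
Let $X$ be a projective variety over $k$, of any dimension.
\begin{itemize}
\item[a)] Finitely many codimension one distributions on $X$, integrable or not, become simultaneously log canonical on a smooth proper orbifold model.
\item[b)] For every codimension one web on $X$ there is such a model on which the web is, \'etale locally, a superposition of log canonical foliations.
\end{itemize}
\end{corollary}

Let us place this among earlier results. Codimension one foliations were reduced by Seidenberg \cite{Sei} on surfaces, and by Cano--Cerveau \cite{CC} and Cano \cite{Can} on threefolds. In higher dimension, Fern\'andez-Duque \cite{FD} and Cano--Fern\'andez-Duque \cite{CF} proved local uniformization along rational valuations of rank one. The paper \cite{CF} is our starting point; its induction relies on a truncated Frobenius condition. Global results are known for Darboux integrable foliations \cite{ABTW} and for pull-backs from dimension at most three \cite{BS}. Pairs of foliations on surfaces are treated in \cite{DL}. For vector fields, see \cite{Pan,MP,CRS} in dimension three and \cite[Appendix~C]{GHX} in general. The survey \cite{CS} explains the role of the problem in birational geometry.

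Theorem \ref{teo:main} has the following limitations. It gives log canonical points on an orbifold, whereas \cite{Can,CF} give simple points on a variety, so it does not formally contain those theorems. The morphism $Y\to X$ may modify the regular locus, it is not functorial, and the proof is not effective.

We now describe the method. We present $K'$ as a finite extension of $k(y_1,\ldots,y_n)$ and build the model one variable at a time, as in the fibration method of de Jong \cite{dJ,AdJ,BP}. At the $j$-th step we blow up finitely many discs of the $y_j$-line, which we call \emph{marks}. For a function, the marks are roots of discriminants. For a form, their centers depend also on derivatives. Moreover, Euler's equation shows that one may be tempted to follow a divergent separatrix forever.

To handle this, we regard $\omega$ as an ordinary differential polynomial $P$, by replacing $dy_i$ with $y_i'$. Suppose that a field $E$ contains the coordinates, and that all the derivatives of its elements lie in $E+Ew$ for a single element $w$. Then $P$ has degree at most $m$ in $w$. This observation accounts for the constant $m$ in \eqref{eq:lc}, and it replaces integrability. We show that a disc which avoids such a field needs no blow-up. By compactness, the remaining discs are accounted for by finitely many marks.

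The use of trees of discs and of definability follows \cite{HL}. Combining an analysis of limit valuations with compactness goes back to Zariski, and was used for connections in \cite{Ked}. The function $\varphi$ below is modelled on the weight functions of \cite{MN,Tem}.

Section \ref{sec:discs} contains preliminaries. Sections \ref{sec:rulings} and \ref{sec:enlarge} contain the differential algebra. The marks are defined in Section \ref{sec:marks} and constructed in Section \ref{sec:finite}. In Section \ref{sec:model} we deduce Theorem \ref{teo:main}.

\section{Discs over Valued Fields}\label{sec:discs}
Valuations are written multiplicatively, are trivial on $k$ and may have any rank. We denote by $L^\circ$ and $\widetilde L$ the valuation ring and the residue field of $L$. A bar denotes algebraic closure. We write $U(a,R)$ for the open disc $|y-a|<R$ and $U[a,R]$ for the closed one.

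A family $Z$ of nonzero elements is \emph{Gauss} over a field $E$ if $|\sum e_\alpha Z^\alpha|=\max|e_\alpha Z^\alpha|$ for all $e_\alpha\in E$. This means that $Z$ is algebraically independent over $E$ in the graded residue field. Abhyankar's inequality gives the following fact.
\begin{itemize}
\item[(N)] Let $Z$ be Gauss over $E=\ov E$ and let $c\in\ov{E(Z)}\setminus E$. There is $h\in E$ such that $c-h$ is Gauss over $E$. If $Z$ is Gauss over $E^+\supset E$, then so is $c-h$, and $h$ is a nearest point to $c$ in $E^+$.
\end{itemize}

We use \L o\'s's theorem and quantifier elimination for algebraically closed valued fields, with a sort for the value group \cite{HL}. If $\Psi(\sigma,p)$ is a formula, the condition ``$\Psi(\sigma,p)$ holds for a Gauss variable $\sigma$ with $|\sigma|=r$'' is a formula in $(p,r)$. Hence assertions about absolute values of algebraic functions of bounded degree in Gauss variables are of first order.

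\subsection{Functions on open polydiscs}
Let $L$ be an algebraically closed valued field and let $s=(s_1,\ldots,s_d)$. Denote by $L^\circ\{s\}$ the henselization of $L^\circ[s]$ at the origin of the special fiber, and put $L\{s\}=L\otimes L^\circ\{s\}$. This ring carries the Gauss valuation, given by the largest Taylor coefficient. Its elements can be evaluated at points with $|s_i|<1$ of any algebraically closed valued extension. An element $f\neq0$ is a unit if and only if $|f(0)|=|f|$, and then its absolute value is constant. Weierstrass preparation and division hold \cite{MB}.

\begin{lemma}\label{lem:split}
A polynomial over $L\{s\}$ whose leading coefficient and discriminant are units splits in $L\{s\}$. Thus, if all the nonzero elements of a subring are units, the algebraic closure of its fraction field lies in $L\{s\}$.
\end{lemma}
\begin{proof}
The scheme $\operatorname{Spec}L\{s\}$ is a Milnor fiber of a smooth morphism in residue characteristic zero. Such fibers are simply connected \cite[XV, 2.1]{SGA}.
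\end{proof}

\begin{lemma}\label{lem:hartogs}
Let $L$ have rank one and put $B=L^\circ\{s\}$. Let $\Omega$ be an algebraic closure of $\operatorname{Frac}B$, with an extension of the Gauss valuation, and let $V\subset\Omega$ be a closed disc of radius $r\in|L^*|$. Suppose that $V$ meets $L\otimes B_{\mathfrak q}^{\rm sh}$ for every height one prime $\mathfrak q$ of $\widetilde L\{s\}$ and every isometric $B$-embedding of the strict henselization $B^{\rm sh}_{\mathfrak q}$ in $\Omega$. Then $V$ meets $L\{s\}$.
\end{lemma}
\begin{proof}
The decomposition group of $\Omega$ is the absolute Galois group of $\operatorname{Frac}\widetilde L\{s\}$. By purity of the branch locus, it is topologically generated by the inertia groups of the primes $\mathfrak q$. Each of these fixes a point of $V$, so $V$ is invariant. Averaging an orbit gives a point of $V$ in the henselization of $\operatorname{Frac}B$. By density, $V$ contains a point $g/f$ with $f\in B$, $|f|=1$ and $g\in L\{s\}$.

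After scaling, $g\in B$ and $r=|\rho|$ with $\rho\in L^\circ$. By faithful flatness, $g\in(f,\rho)B_{\mathfrak q}$ for all $\mathfrak q$. After a linear change, $B/(f,\rho)$ is finite and free over $L^\circ\{s_1,\ldots,s_{d-1}\}/\rho$. In the latter ring the elements with nonzero residue are not zero divisors. So $B/(f,\rho)$ injects in the product of its localizations at the primes $\mathfrak q$, and $g\in(f,\rho)$.
\end{proof}

The next proof uses the division trick of Artin \cite{Art}.

\begin{lemma}\label{lem:bounded}
Let $L$ be an ultraproduct of algebraically closed valued fields $L^\iota$, and let $\mathcal R\supset L\{\tau\}$ be the ultraproduct of the rings $L^\iota\{\tau\}$ in one variable. Consider a closed disc of radius $r\in|L|$ in a valued extension of $\mathcal R$. If it contains an element $c\in\mathcal R$ and an element algebraic over $L(\tau)$, then it meets $L\{\tau\}$.
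\end{lemma}
\begin{proof}
We use induction on the degree of a nonzero $Q\in L\{\tau\}[Y]$ with a root in the disc. Let $r_1$ be the distance from $c$ to the roots of $Q_Y$; if $Q$ is linear, take $r_1>\max(|c|,r)$. By induction, an element of $L\{\tau\}$ lies within $r_1$ of $c$. We may therefore assume $r<r_1=1$ and $|c|\leq1$. The residue of $c$ is an algebraic power series. Subtracting a lift, we get $|c|<1$.

Since $Q_Y$ has no root in $U(0,1)$, we can scale $Q$ so that $Q\in L^\circ\{\tau\}[Y]$ and $|Q_Y(0)|=1$. Then $|Q(c)|\leq r$, and $Q_Y(c)$ has the same residue as $Q_Y(0)$. So $Q_Y(c)$ is a unit times a Weierstrass polynomial $W$ of finite degree. Write $c=R+W^2h$, with $R$ a polynomial and $|R|,|h|<1$. Then $Q_Y(R)/W$ is a unit of $L^\circ\{\tau\}$, and
\[
Q(R+WZ)=Q(R)+W^2H(Z),
\]
where $H\in L^\circ\{\tau\}[Z]$, $H(0)=0$ and $H_Z(0)$ is a unit. Let $g$ be the quotient of $Q(R)$ by $W^2$. Dividing $Q(c)$ by $W^2$ gives $|g+H(Wh)|\leq r$. Hensel's lemma gives a root $Z_1\in L^\circ\{\tau\}$ of $g+H$ with $|Z_1-Wh|\leq r$. The element $R+WZ_1$ lies in the disc.
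\end{proof}

\section{Rulings and Frozen Fields}\label{sec:rulings}
A \emph{contractive field} is an algebraically closed valued field with a $k$-derivation such that $|f'|\leq|f|$ for all $f$. This inequality, called monotonicity in \cite{ADH}, passes to algebraic extensions \cite[\S6.3]{ADH}, to coarsenings and to ultraproducts. An element $z$ is \emph{generic} over a subfield $E$ if $z,z',z'',\ldots$ are Gauss over $E$ and have the same absolute value. To a contractive field one can adjoin a generic element, or a Gauss constant, of any prescribed absolute value. We write $E\langle z\rangle=E(z,z',\ldots)$.

Let $k_0$ be an algebraically closed valued field of constants. For differential indeterminates $y_1,\ldots,y_n$ put
\[
K_j=\ov{k_0(y_1,\ldots,y_j)}\ \subset\ \cK_j=\ov{k_0\langle y_1,\ldots,y_j\rangle}.
\]

\begin{definition}
A \emph{line} of level $j$ is a pair $(E,w)$, where $K_j\subset E=\ov E\subset\cK_j$ and $w\in\cK_j$, such that $e'\in E+Ew$ for all $e\in E$. We require that $w=0$ or that $w,w',\ldots$ be algebraically independent over $E$. Given a contractive valuation on $\cK_j$, the line is a \emph{ruling} if $w=0$ or $w$ is generic over $E$.
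\end{definition}

Note that $\cK_j=\ov{E\langle w\rangle}$. If $w\neq0$ and $Q$ is a nonzero differential polynomial with coefficients $q_\alpha\in E$, we put
\[
\delta_Q=\max_\alpha|q_\alpha||w|^{|\alpha|}\big/|Q(w)|\geq1 .
\]
This is multiplicative in $Q$, and the line is a ruling if and only if all the $\delta_Q$ are $1$.

Let $M\supset\cK_{j-1}$ be contractive, $a\in M$ and $R=|\lambda|$ with $\lambda\in M^*$. We define
\[
\cA(U(a,R))=\bigcup_N M\{t_0,\ldots,t_N\},\qquad t_i=(y_j-a)^{(i)}/\lambda .
\]
For a closed disc $U[a,\rho]$, with $\rho$ in any extension of the value group, $\cA(U[a,\rho])$ is the union of these rings for $R\in|M^*|$, $R>\rho$. Lemma \ref{lem:split} applies to both kinds of rings. Put $\partial_i=\partial/\partial y_j^{(i)}$.

\begin{definition}
A \emph{frozen field} on a disc $U$ is an algebraically closed subfield $F\subset\cA(U)$ with the following properties. It contains $K_{j-1}(y_j)$, its elements are algebraic over $\cK_{j-1}\langle y_j\rangle$, and it is stable under the $\partial_i$. Moreover, there is $w\in\cA(U)$, algebraic over $\cK_{j-1}\langle y_j\rangle$, with $\partial_iw\in F$ for all $i$ and $f'\in F+Fw$ for all $f\in F$.
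\end{definition}

The nonzero elements of $F$ are units, so their absolute values do not vary on $U$.

\begin{lemma}\label{lem:complete}
Every frozen field on $U$ lies in a frozen field $F$ for which $w$ can be chosen zero or a non-unit. Then $(F,w)$ is a ruling when $y_j-a$ is generic over $M$, with absolute value the radius of $U$.
\end{lemma}
\begin{proof}
If $w-e$ is a unit for every $e\in F$, replace $(F,w)$ by $(\ov{F(w)},w')$. This is again frozen, by Lemma \ref{lem:split} and the identity $\partial_i(w')=(\partial_iw)'+\partial_{i-1}w$. If the process never stops, the union is a differential field and we take $w=0$. If it stops, replace $w$ by a non-unit $w-e$.

Suppose $w\neq0$ and put $\mu=\max|\partial_iw|$. At radius $\rho$ we have
\begin{equation}\label{eq:w}
|w|_\rho=\max(|w(a)|,\mu\rho).
\end{equation}
If $U=U[a,\rho]$, then $|w(a)|\leq\mu\rho$ because $w$ is not a unit. At this radius the elements of $F$ have constant leading forms. Hence the leading form of $w$ is a nonconstant affine function of the $(y_j-a)^{(i)}$. Each derivation raises its order by one, so $w$ is generic over $F$. If $U=U(a,R)$, then $|w(a)|<\mu R$. The same argument applies to all $\rho<R$ near $R$, and we let $\rho$ tend to $R$.
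\end{proof}

\begin{lemma}\label{lem:frozen}
Let $E\subset\cK_{j-1}$ be of one of the following types:
\begin{itemize}
\item[i)] $E$ is the field of a ruling;
\item[ii)] $E=K_{j-1}$, and for each $i<j$ some $z_i=y_i-c_i$, with $c_i\in K_{i-1}$, is generic over $\cK_{i-1}$.
\end{itemize}
Then every disc $U$ disjoint from $E$ carries a frozen field containing $E$. The same holds for an open disc $U(a,R)$ and any line $(E,w)$ with $w\neq0$, provided that
\begin{equation}\label{eq:far}
|a-e|\geq R\,\delta_Q\qquad\text{for all }e\in E\text{ and all }Q.
\end{equation}
\end{lemma}
\begin{proof}
If $U$ is disjoint from $\cK_{j-1}$, take the algebraic closure of $\cK_{j-1}[y_j]$, with the parameter $y_j'$. Otherwise, choose $c\in U\cap\cK_{j-1}$, take $h\in E$ as in (N), and put $z=c-h$.

\emph{Type i).} We claim that $z$ is generic over $E$. Adjoining Gauss constants and scaling, we may assume $|w|=|z|=1$. Let $\kappa_q$ be the algebraic closure of $\widetilde E(\tilde w,\ldots,\tilde w^{(q)})$. The residual derivation maps $\widetilde E$ to $\kappa_0$. Let $q\geq 0$ be least with $\tilde z\in\kappa_q$. Then $\tilde z'\in\kappa_q+\kappa_q^*\,\tilde w^{(q+1)}$. By induction $\tilde z^{(i)}\in\kappa_{q+i}\setminus\kappa_{q+i-1}$ for $i\geq1$, which proves the claim.

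Now $U\subset U(c,|z|)$. By the claim, each nonzero element of $E[y_j-h,(y_j-h)',\ldots]$ attains its Gauss value on $U(c,|z|)$ at $y_j=c$, so it is a unit. The algebraic closure of this ring is frozen, with the same parameter $w$.

\emph{Type ii).} Let $E_i$ be the algebraic closure of the field generated by $K_{j-1}$ and the derivatives of the $z_l$ with $l\neq i$. Then $(E_i,z_i')$ is a ruling. The graded residue of $z$ depends on the derivatives of some $z_i$. For this $i$ the disc $U$ is disjoint from $E_i$, and type i) applies.

Finally, assume \eqref{eq:far}. Let $H$ be the convex subgroup generated by the $\delta_Q$. If $H$ is trivial we are in type i). Otherwise, coarsen the valuation by $H$. The line becomes a ruling and the coarse closed disc $U[a,R]$ is disjoint from $E$. In the polynomial ring found above, the constant term at $a$ of each nonzero element strictly dominates the other terms at radius $R$. This remains true for the original valuation, so the same ring gives a frozen field on $U(a,R)$.
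\end{proof}

\section{Enlargement of Discs}\label{sec:enlarge}
Fix a symmetric form of degree $m$ with coefficients in $K_n$. Let $P\in\cK_n$ be obtained from it by replacing $dy_i$ with $y_i'$.

A \emph{flag} of level $j$ over a contractive field $M\supset\cK_{j-1}$ is a chain of contractive fields $M=M_{j-1}\subset\cdots\subset M_n$, with compatible differential embeddings $\cK_i\subset M_i$, and elements $c_i\in M_{i-1}$ such that $y_i-c_i$ is generic over $M_{i-1}$. We put
\[
r_i=|y_i-c_i|,\qquad \varphi=|P|\big/(r_j\cdots r_n)^m.
\]
Given a finite set $S\subset\cK_n$, a second flag over $M$ \emph{improves} the first if it gives the same absolute values to the elements of $S$ and its $\varphi$ is not larger. Values are compared in a common ordered group, which we enlarge when necessary.

\begin{proposition}\label{prop:enlarge}
Consider a flag of level $j$ over $M$.
\begin{itemize}
\item[a)] Let $E$ be of type i) or ii), and let $S\subset\ov{E(y_j,\ldots,y_n)}$. The flag can be improved so that $c_i\in E_{i-1}$ for all $i$. Here $E_{j-1}=E$, and $E_i=\ov{E_{i-1}\langle y_i-c_i\rangle}$ in type i), while $E_i=K_i$ in type ii).
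\item[b)] Let $F$ be frozen on $U=U(a,R)$, and assume $c_j\in U$ and $r_j<R$. Embed $F$ in $\cK_j$ by evaluation, and let $S\subset\ov{F(y_{j+1},\ldots,y_n)}$. The flag can be improved so that $r_j=R$ and the embedding of $F$ is induced by an isometric embedding of $\cA(U)$.
\end{itemize}
\end{proposition}
\begin{proof}
We use descending induction on $j$; for $j=n+1$ there is nothing to prove.

\emph{A first enlargement.} Suppose that $U[c_j,r_j]$ carries a frozen field $F$ with $S\subset\ov{F(y_{j+1},\ldots,y_n)}$. We claim that there is $R_1>r_j$ in $|M^*|$ such that every $\rho\in|M^*|$ with $r_j<\rho\leq R_1$ is the first radius of an improvement.

By Lemma \ref{lem:complete} we may assume that $(F,w)$ is a ruling at radius $r_j$. Apply a) at level $j+1$ to it. We get elements $z_i=y_i-c_i$, for $i>j$, and the field $E_n=\ov{F\langle z\rangle}\supset S$. Every $y_i'$ lies in $E_n+E_nw$, so
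\[
P=p_0+p_1w+\cdots+p_mw^m,\qquad p_i\in E_n .
\]
The element $y_j-c_j$ is generic over $M^z=\ov{M\langle z\rangle}$. Let $\cA^z_\rho$ be the ring of $U(c_j,\rho)$ over $M^z$. A nonzero differential polynomial in $z$ over $F$ is a unit of $\cA^z_\rho$ as soon as its nonzero coefficients are units. By Lemma \ref{lem:split}, there is $R_1>r_j$ in $|M^*|$ such that $w\in\cA^z_{R_1}$ and the nonzero elements among $S$, the $p_i$ and the $\partial_iw$ are units of $\cA^z_{R_1}$.

For $r_j<\rho\leq R_1$, extend the Gauss valuation of $\cA^z_\rho$ to the algebraic closure of its fraction field, which contains $\cK_n$. This gives a flag with radii $\rho,r_{j+1},\ldots,r_n$ and with unchanged values on $S$. By \eqref{eq:w} and the genericity of $w$ at radius $r_j$,
\[
|P|_\rho\leq\max_i|p_i||w|_\rho^i\leq(\rho/r_j)^m\max_i|p_i||w|^i_{r_j}=(\rho/r_j)^m|P|_{r_j}.
\]
The claim follows. In the situation of b) we only take $\rho\leq R$. Then $\cA(U)\subset\cA^z_\rho$, so the embedding of the original field $F$ is still induced by $\cA(U)$.

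\emph{No accumulation.} Consider the radii $\rho\in\{r_j\}\cup|M^*|$ attained by improvements with the same center $c_j$. In case b), we require $\rho\leq R$ and that the embedding of $F$ be induced by $\cA(U)$. Suppose that none of the discs $U[c_j,\rho]$ meets $E$ in case a), or that all these radii are smaller than $R$ in case b). A cofinal ultraproduct of these improvements is an improvement over $M$ whose first radius $\rho^*$ is at least as large as all of them. The disc $U[c_j,\rho^*]$ still misses $E$, respectively lies in $U$. It carries a frozen field, by Lemma \ref{lem:frozen} or by hypothesis. The claim gives an attained radius in $|M^*|$ larger than $\rho^*$, a contradiction.

This proves b). In a) we may now take $c_j\in E$. Then $E_j$ has the same type as $E$, and we apply a) at level $j+1$.
\end{proof}

\begin{remark}\label{rk:radii}
Suppose $c_i\in\cK_{i-1}$ for all $i$. Then the valuation on $\cK_n$ extends a Gauss valuation in the fixed variables $(y_i-c_i)^{(l)}$. The existence of such an extension, with prescribed values on $S$ and with $\varphi$ below a given bound, is a first order condition on the radii. So the radii may be chosen in any nontrivial divisible group containing $|M^*|$ and the given values.
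\end{remark}

\section{Marks and Boxes}\label{sec:marks}
From now on $K_j$ and $\cK_j$ refer to $k_0=k$. Let $C=\ov{k(\varpi)}$ with $|\varpi|<1$, and let $\Gamma=|\varpi|^{\mathbb Q}$. The fields obtained for $k_0=C$ are denoted by $K_j^C$ and $\cK_j^C$.

Choose a transcendence basis $y_1,\ldots,y_n$ of $k(X)$. Log canonicity is \'etale local, so we may enlarge $K'$ to a Galois extension $k(y,u)$ of $k(y)$. We add to the $\omega_i$ all their conjugates. Choose $0\neq\Delta_n\in k[y]$ such that $u$ is integral over $k[y,1/\Delta_n]$ with invertible discriminant. We also require that, over $\Delta_n\neq0$, the $\omega_i$ are regular and nowhere zero, and the nonzero ratios of homogeneous coordinates of $X$ are units.

\subsection{Towers}
A \emph{tower} of level $j$ is a contractive valuation on $\cK_j^C$, extending that of $C$ and with values in $\Gamma$, such that for each $i\leq j$ some $y_i-c_i$, with $c_i\in K^C_{i-1}$, is generic over $\cK^C_{i-1}$.

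If the residues of $f_1,\ldots,f_j\in K_j^C$ form a transcendence basis, the higher derivatives $f_i',f_i'',\ldots$ are Gauss over $K_j^C$, of absolute value one. So a tower is determined, up to conjugation, by its restriction to $K_j^C$. Every $\Gamma$-valued extension to $K^C_j$ of residual transcendence degree $j$ occurs. A tower $v$ of level $n$ is a flag, and $\varphi(v)$ depends only on its restriction to $C(y,u)$. Inequalities for $\varphi$ will be understood for each of the forms $\omega_i$.

\begin{definition}
A \emph{system of marks} at level $l$ consists of the following.
\begin{itemize}
\item A finite set $A_l\subset\cK_{l-1}$, stable under conjugation over $k\langle y_1,\ldots,y_{l-1}\rangle$, which contains $0$ and the roots of $\Delta_l$ as a polynomial in $y_l$.
\item For each $c\in A_l$, a function $r_c$ of the valuation on $\cK_{l-1}$, which is a maximum of minima of absolute values of finitely many fixed elements. The family $(r_c)$ is equivariant under conjugation, and $r_c=0$ if $c\in K_{l-1}$.
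\item A nonzero $\Delta_{l-1}\in k[y_1,\ldots,y_{l-1}]$ such that, where $\Delta_{l-1}\neq0$, the leading coefficient of $\Delta_l$ is invertible and $\prod_{c\in A_l\cap K_{l-1}}(y_l-c)$ is regular with invertible discriminant.
\end{itemize}
Over a tower of level $l-1$, the \emph{mark} of $c$ is the smallest closed disc that contains $U[c,r_c]$ and meets $K^C_{l-1}$.
\end{definition}

The mark exists by (N). Its radius is zero exactly when $c\in K_{l-1}$. The set of marks depends only on the valuation of $K^C_{l-1}$. A disc is \emph{unmarked} if it contains no mark. We say that the marks are \emph{separated in a ring} if they have centers in it, and the difference of any two centers is either a unit or bounded by the larger of the two radii.

\subsection{Boxes and slices}
Fix a tower of level $j-1$ and an algebraically closed valued field $L\supset K^C_{j-1}$ with value group $\Gamma$. A \emph{box} of levels $j,\ldots,i$ is a substitution
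\[
y_l=c_l+\lambda_ls_l,\qquad c_l\in L\{s_j,\ldots,s_{l-1}\},\quad\lambda_l\in L^*.
\]
Suppose that the Gauss valuation induces a tower of level $l-1$. The box is \emph{adapted at level $l$} if every mark is of the form $U[c,r]$, where $c\in L\{s_j,\ldots,s_{l-1}\}$ and $y_l-c$ is a unit or satisfies $|y_l-c|\leq r$, and if
\[
|\lambda_l|=\min_{U[c,r]}\max(|y_l-c|,r).
\]
Then $U[c_l,|\lambda_l|]$ contains a mark, so the Gauss valuation induces a tower of level $l$. A \emph{box over $U$} has first disc $U(c_j,|\lambda_j|)=U$ and is adapted at the levels $l>j$.

A tower $v$ of level $n$ \emph{lies in} a box of levels $j,\ldots,n$ if an isometric $K^C_{j-1}$-embedding $(K_n^C,v)\to L$ sends $(y_j,\ldots,y_n)$ to the point $s=0$. In the cases below $\Delta_n$ is a unit on the box, by induction on the level. Thus $u$ has a unique branch in $L\{s\}$ with the given value at $s=0$. We use this branch to define the \emph{Gauss tower} $\beta$ of the box.

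A \emph{slice} over $U=U(a,|\lambda_j|)$ is a substitution
\[
y_j=a+\lambda_jt,\qquad y_l=c_l+\lambda_l\sigma_l\quad(j<l<i),\qquad c_l\in L_{l-1}\{t\}.
\]
Here $L_j=L$ and $L_l=\ov{L_{l-1}(\sigma_l)}$, where $\sigma_l$ is Gauss of absolute value one. We require each $U[c_l,|\lambda_l|]$ to contain a mark for the Gauss valuation. We will use the following observation.
\begin{itemize}
\item[(S)] If an algebraically closed field $N\subset L_{l-1}\{t\}$ meets $U[c_l,|\lambda_l|]$, then $\ov{N(y_l)}\subset L_l\{t\}$.
\end{itemize}
Indeed, $y_l-e$ is a unit for every $e\in N$, and Lemma \ref{lem:split} applies.

\begin{definition}\label{def:good}
Suppose that marks are given at the levels $l>j$. Let $U$ be an open disc over a tower of level $j-1$, with center in $K^C_{j-1}$ and radius in $\Gamma$. It is \emph{good} if $\Delta_j$ is a unit on $U$ and:
\begin{itemize}
\item[1)] on every slice over $U$, the marks of the next level $i$ are separated in $L_{i-1}\{t\}$;
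\item[2)] $\varphi(v)\geq\varphi(\beta)$ whenever $v$ lies in a box over $U$ with Gauss tower $\beta$.
\end{itemize}
Systems of marks at the levels $j,\ldots,n$ are \emph{valid} if all the unmarked discs of this kind, at all these levels, are good.
\end{definition}

\begin{lemma}\label{lem:valid}
Assume that the marks at the levels $j,\ldots,n$ are valid.
\begin{itemize}
\item[a)] On an adapted box of levels $j,\ldots,i-1$, the marks of level $i$ are separated in $L\{s\}$. Every point of $L^{n-j+1}$ with coordinates algebraically independent over $K^C_{j-1}$ is the origin of an adapted box.
\item[b)] If $v$ lies in an adapted box with Gauss tower $\beta$, then $\varphi(v)\geq\varphi(\beta)$.
\end{itemize}
\end{lemma}
\begin{proof}
a) Let $\mathfrak q$ be a height one prime of $\widetilde L\{s\}$, and let $l$ be least such that $\mathfrak q\cap\widetilde L[s_j,\ldots,s_l]\neq0$. The coordinates other than $s_l$ are algebraically independent modulo $\mathfrak q$. Strict henselization at $\mathfrak q$ turns the box into a slice starting at level $l$, over $\ov{L(s_j,\ldots,s_{l-1})}$, with $t=s_l-g$ for a suitable $g$ in this field. Its first disc is unmarked, since the box is adapted. If this disc meets $K^C_{l-1}$, it is good. If not, Lemma \ref{lem:split} and (S) show that the ring of the slice contains $K^C_{i-1}$. In both cases the marks are separated in this ring.

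By Lemma \ref{lem:hartogs}, the marks of positive radius have centers in $L\{s\}$. Those of radius zero do so by Lemma \ref{lem:split} and the choice of $\Delta_{i-1}$. Being a unit can be checked at the primes $\mathfrak q$, so the marks are separated.

Given the next coordinate $\gamma_i$ of a point, choose a mark $U[c,r]$ minimizing $\max(|\gamma_i-c(0)|,r)$, and let $|\lambda_i|$ be this minimum. By separation, $y_i=\gamma_i+c-c(0)+\lambda_is_i$ is adapted at level $i$.

b) The first disc is unmarked. If it meets $K^C_{j-1}$, it is good. Otherwise consider the slice with $t=s_j$ and $\sigma_l=s_l$. As above, its ring contains $K_n^C$. Evaluation at $t=0$ is isometric on this field. It identifies $\beta$ and its marks with the Gauss tower and the marks of the box $s_j=0$. This is an adapted box of levels $j+1,\ldots,n$ in which $v$ lies, and we conclude by descending induction on $j$.
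\end{proof}

\section{Finiteness of the Marks}\label{sec:finite}
The goal of this section is the following statement.

\begin{theorem}\label{teo:marks}
There are valid systems of marks at the levels $1,\ldots,n$.
\end{theorem}

The degrees of the functions that define a box are not bounded in advance. We first replace the relation ``lying in a box'' by one that passes through ultraproducts.

\subsection{Arcs}
Fix $j$. A \emph{datum} $\cD$ over an algebraically closed valued field $F$ consists of a valued finite extension $N$ of $F(y_{j+1},\ldots,y_n)$, an element $u\in N$, and finitely many closed discs for each $l>j$, called its marks of level $l$. We require that $y_l-e_l$ be Gauss over $F(y_{j+1},\ldots,y_{l-1})$ for some $e_l\in N$ algebraic over this field. The marks of level $l$ have centers of the same kind. A tower of level $n$, with its marks, gives a datum over $K_j^C$.

Let $L\supset F$ be an algebraically closed valued field and $\gamma=(\gamma_{j+1},\ldots,\gamma_n,\gamma_u)$ a point over $L$. We say that $\cD$ \emph{reaches} $\gamma$ if there are algebraically closed valued fields $L=L_j\subset\cdots\subset L_n$, elements $\sigma_l\in L_l$ that are Gauss over $L_{l-1}$ with $|\sigma_l|=|y_l-e_l|$, and an isometric $F$-embedding of $N$ in an algebraic closure of $\operatorname{Frac}L_n\{\tau\}$, such that:
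\begin{itemize}
\item $y_l=\gamma_l+g_l+\sigma_l\tau$ with $g_l\in\tau L_{l-1}\{\tau\}$, and $u\in L_n\{\tau\}$ with $u(0)=\gamma_u$;
\item each mark of level $l$ is of the form $U[c,r]$, where $c\in L_{l-1}\{\tau\}$ and $y_l-c$ is a unit or satisfies $|y_l-c|\leq r$.
\end{itemize}
This relation is unchanged if we extend $F$ inside $L$, enlarge $N$, or choose other centers for the discs.

Fix the degrees of \'etale equations for $g_l$, $u$ and the centers $c$. Then the relation is expressed by a first order formula in $\gamma$ and in the coefficients and radii that define $\cD$. Indeed, the valuation of $N$ is singled out by finitely many inequalities, and the formula alternates existential quantifiers on coefficients with the Gauss variables $\sigma_l$.

\begin{lemma}\label{lem:reach}
Assume that the marks at the levels $l>j$ are valid. Let $v$ and $\beta$ be towers of level $n$ that agree at level $j$. If the datum of $\beta$ reaches the point $(y_{j+1},\ldots,y_n,u)$ of $(K_n^C,v)$, then $\varphi(v)\geq\varphi(\beta)$.
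\end{lemma}
\begin{proof}
Take an adapted box with this origin. We show by induction on $l$ that the arc lies in the box, with $s_l(0)=0$, and that it induces the Gauss valuation of the box. Assume this below level $l$. Then the arc and the box have the same marks of level $l$. Their centers, as functions of $\tau$, agree up to the radius $r$. For each mark, $\max(|y_l-c|,r)$ can be computed at the origin, both on the arc and on the box. Taking the minimum gives $|\sigma_l|=|\lambda_l|$ and $|y_l-c_l|\leq|\lambda_l|$ on the arc, as required.

So the Gauss tower of the box agrees with $\beta$ on $K_j^C(y,u)$. Apply Lemma \ref{lem:valid}~b).
\end{proof}

\subsection{Limit discs}
Our systems of marks have a special form. At level $l$ we fix $A_l$ and, for \emph{every} line $\pi=(E,w)$ of level $l-1$ with $w\neq0$, a finite set $T_\pi$ of pairs $(e,Q)$. Here $e\in E$ and $Q$ is a nonzero differential polynomial over $E$. We include the pairs $(c,1)$ for $c\in A_l\cap K_{l-1}$. A \emph{finite} set $\Pi$ of lines, of various levels, then determines
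\begin{equation}\label{eq:radius}
r_c=\max_{\pi}\ \min_{(e,Q)\in T_\pi}|c-e|/\delta_Q .
\end{equation}
The maximum runs over the lines of level $l-1$ in $\Pi$ and over the conjugates of the data $(\pi,T_\pi)$. It involves finitely many functions, and the empty maximum is $0$.

\begin{proposition}\label{prop:limit}
Fix such data at the levels $l>j$. Consider a family, indexed by $\iota$, of finite sets $\Pi^\iota$ that give valid marks at these levels, towers $b^\iota$ of level $j-1$, and open discs $U^\iota$ over them as in Definition \ref{def:good}. Take an ultrafilter such that every line of level at least $j$, with $w\neq0$, belongs to almost all the $\Pi^\iota$. Let $M$ be the ultraproduct of the fields $(\cK^C_{j-1},b^\iota)$, and let $U$ be the limit disc over $M$. If $U$ carries a frozen field for $k_0=k$, then almost all the $U^\iota$ are good.
\end{proposition}
\begin{proof}
Take $(F,w)$ as in Lemma \ref{lem:complete}. Since $\Delta_j\in F$, it is a unit on almost all the $U^\iota$.

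\emph{Step 1. The marks are defined over $F$.} Take slices over the $U^\iota$, of levels $j,\ldots,i-1$. By quantifier elimination, condition 1) is insensitive to extensions of $L$, so we may assume $L\supset\cK^C_{j-1}$. Add the variables $t_1,t_2,\ldots$, which stand for the derivatives of $y_j$, to $t_0=t$. Let $\mathcal B_l$ be the ultraproduct of the rings $L_l\{t_0,t_1,\ldots\}$. It contains $\cA(U)$. Choose the towers of the slices compatibly with the Gauss valuations of these rings. In the limit, $F$ becomes a subfield of $\cK_j$ and $(F,w)$ is a ruling.

Put $N_l=\ov{F(y_{j+1},\ldots,y_l)}$. We claim that $N_l\subset\mathcal B_l$ and that every mark of level $l+1$ meets $N_l$. Assume this for smaller indices. The discs of the slice contain marks, so they have centers $e_q\in N_{q-1}$ for $j<q\leq l$. The first assertion follows as in (S).

Put $z_q=y_q-e_q$ and $E_l=\ov{F\langle z_{j+1},\ldots,z_l\rangle}$. Then $(E_l,w)$ is a ruling. If $w=0$, then $E_l=\cK_l$. If $w\neq0$, this line belongs to almost all the $\Pi^\iota$, and in the limit its $\delta_Q$ are equal to $1$. In either case, by \eqref{eq:radius}, each mark of level $l+1$ contains a point $e\in E_l$. The derivatives of the $z_q$ are Gauss over the ultraproduct of the fields $\ov{\cK_j^C(y_{j+1},\ldots,y_l)}$. This ultraproduct contains $N_l$ and a point of the mark. By (N), a point of $N_l$ nearest to $e$ lies in the mark. The claim follows.

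\emph{Step 2. Condition 1).} The marks of level $i$ have centers $e$ in the field $N_{i-1}\subset\mathcal B_{i-1}$, and their differences are units or zero. For $q\geq1$ the derivation $\partial/\partial t_q$ is contractive and vanishes on $K^C_{i-1}$. So $|\partial e/\partial t_q|$ is at most the radius of the mark, and $e(t_0,0,0,\ldots)$ is also a center. Thus the marks are separated on almost all the slices. Since the slices were arbitrary, condition 1) holds for almost all $\iota$.

\emph{Step 3. An arc of finite degree.} Suppose that condition 2) fails for almost all $\iota$. We obtain one of the forms $\omega_i$, boxes over the $U^\iota$, and towers with $\varphi(v^\iota)<\varphi(\beta^\iota)$. Extend $L$ so that it contains $(\cK_n^C,v^\iota)$. Apply Step 1 to the slices with $\sigma_l=s_l$. It shows that the limit of the $\beta^\iota$, with its marks, comes from a datum $\cD$ over $F$.

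Evaluate $t_0,t_1,\ldots$ at their values for $v^\iota$. This is isometric on $N_n$. It identifies $\cD$ with the limit datum of the fiber boxes $s_j=0$. Let $\gamma$ be the limit of their origins, together with the value of $u$. The limit of the $v^\iota$ is a flag over $M$. After a conjugation that fixes $y$ and $u$, its embedding of $F$ is this evaluation.

We claim that $\cD$ reaches $\gamma$. We construct the arc inside the fiber boxes, one coordinate at a time, taking for $L_l$ ultraproducts of Gauss extensions. Suppose that $y_{j+1},\ldots,y_{l-1}$ are already in $L_{l-1}\{\tau\}$ and induce the Gauss valuation of the fiber box. Along the arc, the center $c_l$ of the box is an element of the ring $\mathcal R$ of Lemma \ref{lem:bounded}. It lies within $|\lambda_l|$ of $e_l$, which is algebraic over $L_{l-1}(\tau)$. The lemma gives $c_l^*\in L_{l-1}\{\tau\}$ in the same disc. Put
\[
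y_l=\gamma_l+c_l^*-c_l^*(0)+\sigma_l\tau,\qquad|\sigma_l|=|\lambda_l|.
\]
The arc stays in the box and induces its Gauss valuation. The same lemma gives centers for the marks, and Lemma \ref{lem:split} gives $u$. The claim follows.

Let $\Theta$ be a formula that witnesses this. By quantifier elimination, there is a finite set $S\subset N_n$ such that the truth of $\Theta$ depends only on the radii of $\cD$ and the absolute values on $S$.

\emph{Step 4. Condition 2).} Apply Proposition \ref{prop:enlarge}~b) to the limit of the $v^\iota$, with this set $S$. We get a flag whose first radius is that of $U$, which satisfies $\Theta$, and whose $\varphi$ is smaller than the limit of the $\varphi(\beta^\iota)$. It agrees with the limit of the $\beta^\iota$ on $F\cdot\cK_{j-1}\langle y_j\rangle$. Since $N_n$ and $\cK_j$ are linearly disjoint over $F$, we can conjugate it, fixing $N_n$, so that they agree on $\cK_j$.

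By Proposition \ref{prop:enlarge}~a) for the ruling $(\cK_j,0)$, we may also assume $c_l\in\cK_{l-1}$ for $l>j$. Now apply Remark \ref{rk:radii} and \L o\'s's theorem. For almost all $\iota$, we obtain a flag of level $j+1$ over $(\cK^C_j,\beta^\iota)$ that has smaller $\varphi$ than $\beta^\iota$, and whose point is reached by the datum of $\beta^\iota$.

Fix such an $\iota$. This datum is defined over $K^C_j$. So the fact that it reaches the point is guaranteed by the absolute values of finitely many elements of $K_n^C$. Apply Proposition \ref{prop:enlarge}~a) in type ii), with $k_0=C$, and then Remark \ref{rk:radii}. The flag becomes a tower with the same two properties. This contradicts Lemma \ref{lem:reach}.
\end{proof}

\subsection{Proof of Theorem \ref{teo:marks}}
We prove the following assertion by descending induction on $j$:
\begin{quote}
The sets $A_l$ and $T_\pi$ can be chosen at the levels $l\geq j$ so that every finite set of lines is contained in one that gives valid marks at these levels.
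\end{quote}
Assume it for $j+1$. Below, $\Pi$ denotes a valid choice for the levels $l>j$, and a \emph{bad} disc is a disc of level $j$ that is not good for $\Pi$.

First, there is a finite set $A_j\subset\cK_{j-1}$ such that, for all sufficiently large $\Pi$, every bad disc meets $A_j$. Otherwise we could choose bad discs that avoid larger and larger finite sets, for larger and larger $\Pi$. Along a cofinal ultrafilter, the limit disc is disjoint from $\cK_{j-1}$. This contradicts Lemma \ref{lem:frozen} and Proposition \ref{prop:limit}. Enlarge $A_j$ by adding $0$, the roots of $\Delta_j$ and all conjugates, and choose $\Delta_{j-1}$.

Second, let $\pi=(E,w)$ be a line of level $j-1$ with $w\neq0$. There is a finite set $T_\pi$ such that, for all sufficiently large $\Pi$, every bad disc $U(a,R)$ satisfies
\[
|a-e|<R\,\delta_Q\qquad\text{for some }(e,Q)\in T_\pi .
\]
Otherwise a limit of bad discs would satisfy \eqref{eq:far}, with the same contradiction. Badness is invariant under conjugation, so this holds also for the conjugates of $(\pi,T_\pi)$. Add to $T_\pi$ the required pairs $(c,1)$.

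Now take finitely many lines of level $j-1$, and then take $\Pi$ large enough for $A_j$ and for each of them. A bad disc $U(a,R)$ contains some $c\in A_j$. Since $\delta_Q\geq1$, formula \eqref{eq:radius} gives $r_c<R$. As $a\in K^C_{j-1}$, the disc contains the mark of $c$. So all the unmarked discs of level $j$ are good.\qed

\section{Construction of the Orbifold Model}\label{sec:model}
Fix valid marks at all levels. A \emph{toroidal modification} of an orbifold pair is a composition of logarithmic blow-ups and root constructions along the boundary that gives another orbifold pair. We use the fact that a toroidal Deligne--Mumford stack can be made smooth, with simple normal crossings boundary, by logarithmic blow-ups; see \cite[\S3]{IT}.

Let $(S,D)$ be an orbifold pair, and let $L\supset C$ be algebraically closed with value group $\Gamma$. A point $\gamma\in(S\setminus D)(L)$ extends to $L^\circ$. Take \'etale coordinates $(x,z)$ at its center, with $D=\{x_1\cdots x_q=0\}$ and all the $x_i$ vanishing at the center. The \emph{tube} of $\gamma$ is the open polydisc with coordinates $x_i/x_i(\gamma)-1$ and $z-z(\gamma)$. Tubes are unchanged by logarithmically \'etale morphisms, and in particular by toroidal modifications.

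Let $\xi$ denote the derivatives of $\log x_i$ and of $z$, of orders from one up to a large bound. They are coordinates on a bundle $J\to S$ of affine spaces, which is compatible with toroidal modifications. For a stratum $Z$ of $(S,D)$, let $\mathcal O_Z^J$ be the strict henselization of $J$ at the generic point of $J|_Z$. If $\gamma$ is centered on $Z$, the Gauss tower of its tube induces on $\mathcal O^J_Z$ the monomial valuation with weights $|x_i(\gamma)|$.

\begin{lemma}\label{lem:monomial}
Consider finitely many nonzero algebraic functions on $J$. After a toroidal modification, each of their conjugates is a Laurent monomial in $x$ times a unit in every $\mathcal O_Z^J$. These monomials and $1$ are totally ordered by divisibility.
\end{lemma}
\begin{proof}
For a rational function, principalize the ideals generated by the monomials that occur in its numerator and denominator, along each stratum. Do this for the coefficients and the discriminant of a separable polynomial having the given functions as roots. Then apply Abhyankar's lemma. A further logarithmic blow-up orders the monomials.
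\end{proof}

\begin{proposition}\label{prop:model}
For $0\leq j\leq n$ there is an orbifold pair $(S_j,D_j)$ such that $S_j\setminus D_j$ is an open subset of $\{\Delta_j\neq0\}\subset\mathbb A^j$, and every tube is, in suitable coordinates, an adapted box of levels $1,\ldots,j$.
\end{proposition}
\begin{proof}
Let $S_0$ be a point, and suppose that $S=S_{j-1}$ is constructed. Apply Lemma \ref{lem:monomial} to the nonzero functions among the $c\in A_j$, their differences, their partial derivatives in $\xi$, and the elements that define the $r_c$.

\emph{The marks along a stratum.} Along a stratum $Z$, let $\mu_c$ be the monomial, or zero, such that $|\mu_c|=\max(r_c,|\partial c/\partial\xi|)$ for all monomial valuations. Expand $c=\sum c_\alpha x^\alpha$ with $c_\alpha\in\ov{k(z,\xi)}$. Let $a_c$ be the sum of the terms not divisible by $\mu_c$. Its coefficients do not depend on $\xi$. It is a finite combination of restrictions of derivatives in $x$ of an algebraic series, with monomial coefficients. Hence it is algebraic over $k(x,z)$. The derivations $\partial/\partial\xi$ are contractive and vanish on $K^C_{j-1}$, so the mark of $c$ is $U[a_c,|\mu_c|]$.

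\emph{The marks at a closed point.} Let $p\in Z$ be the point $z=0$. For positive rational numbers $\nu_i$, consider the tube $x_i=\varpi^{\nu_i}(1+s_i)$ over $C$. By Lemma \ref{lem:valid}~a), the mark of $c$ has a center in $C\{s,z\}$. Comparing expansions in $\varpi$, we get
\[
\sum_{\langle\nu,\alpha\rangle=d}c_\alpha(z)(1+s)^\alpha\in k\{s,z\}\qquad\text{whenever }|\varpi|^d>|\mu_c|.
\]
So each $c_\alpha$ in this finite sum lies in $k\{z\}$. Every term of $a_c$ occurs in such a sum for some $\nu$. Being algebraic, $a_c$ belongs to $k\{x,z\}[1/x_1\cdots x_q]$. By the separation of the marks, $a_c-a_{\hat c}$ either lies in $(\mu_c,\mu_{\hat c})$ or is a monomial times a unit at $p$.

The class of $a_c$ modulo $\mu_c$ is characterized by $c-a_c\in\mu_c\mathcal O_Z^J$. This condition persists along the neighboring strata. Thus the unordered family of fractional ideals $I_c=(y_j-a_c,\mu_c)$ is well defined \'etale locally over $S$.

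\emph{The family of curves.} Take the normalized blow-up of $S\times\mathbb P^1$ along the product of all the $I_c+I_{\hat c}$ and all the $I_c+\mathcal O$. At a point of this blow-up, the $I_c$ are invertible and totally ordered. Let $I_c$ be the smallest one, and put $\zeta=y_j-a_c$. All the ideals in question are then of the form $(\zeta,\eta)$, with $\eta$ a monomial or zero. So the blow-up is locally the toric chain of projective lines defined by the ratios $\zeta/\eta$.

As boundary we take the preimage of $D_{j-1}$, the section $y_j=\infty$, and the sections $y_j=c$ for $c\in A_j\cap K_{j-1}$. If $\mu_c\neq0$, the section $\zeta=0$ is not in the boundary, and near it the family is smooth with coordinate $\zeta/\mu_c$. Hence the family is logarithmically smooth over $S$.

A tube of this family is obtained from a tube of $S$ by adding the coordinate
\[
y_j=a_c+\zeta(\gamma)+\lambda_js_j,\qquad|\lambda_j|=\max(|\zeta(\gamma)|,|\mu_c(\gamma)|).
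\]
This is the adapted box of Lemma \ref{lem:valid}~a). Let $(S_j,D_j)$ be a toroidal resolution of the family. The function $\Delta_j$ is invertible off $D_j$, by the choice of $A_j$ and $\Delta_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
By Abhyankar's lemma, after a toroidal modification the normalization $Y'$ of $S_n$ in $k(y,u)$ is finite \'etale over $S_n$. Then so is the normalization $Y$ in $k(X)$, and a) holds. The nonzero ratios of homogeneous coordinates of $X$ are monomials times units. Apply Lemma \ref{lem:monomial} to them and to the differential polynomials $P$ of the $\omega_i$. Then $Y\to X$ is a morphism. Moreover, each of the forms is locally $\omega=x^\alpha\omega_0$, where $\omega_0$ has no zeros in codimension one and has logarithmic norm one for every monomial valuation.

Let $G$ be a divisor over a chart of $Y'$. Extend the valuation $|\varpi|^{\ord_G}$, with $\varpi$ as a Gauss variable, to a tower $v$. It lies in the tube of its tautological point over $K_n^C$. This tube is an adapted box; let $\beta$ be its Gauss tower. By Lemma \ref{lem:valid}~b) we have $\varphi(v)\geq\varphi(\beta)$.

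For any tower, $|P|$ is the norm of $\omega$ in a frame $df_1,\ldots,df_n$, where the $f_i$ lift a residual transcendence basis. Likewise, $r_1\cdots r_n$ is the norm of $dy_1\wedge\cdots\wedge dy_n$. For $v$ these are the logarithmic norms along $G$. For $\beta$ they are the monomial logarithmic norms of $(Y',D')$. Write $dy_1\wedge\cdots\wedge dy_n=x^{\alpha'}\theta$, where $\theta$ generates $\Omega^n_{Y'}(\log D')$. Then
\[
|x_i|_v=|x_i|_\beta,\qquad|\omega_0|_\beta=|\theta|_\beta=1,\qquad|\theta|_v=|\varpi|^{A(G)}.
\]
Therefore
\[
1\leq\varphi(v)/\varphi(\beta)=|\varpi|^{\,\ord_G\omega_0-mA(G)} .
\]
Since $|\varpi|<1$, this is \eqref{eq:lc}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABTW} D. Abramovich, A. Belotto da Silva, M. Temkin, J. W\l odarczyk, \emph{Principalization on logarithmically foliated orbifolds}, arXiv:2503.00926.
\bibitem{AdJ} D. Abramovich, A. J. de Jong, \emph{Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom. 6 (1997).
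\bibitem{Art} M. Artin, \emph{On the solutions of analytic equations}, Invent. Math. 5 (1968).
\bibitem{SGA} M. Artin, A. Grothendieck, J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas} (SGA 4), tome 3, Lecture Notes in Math. 305 (1973).
\bibitem{ADH} M. Aschenbrenner, L. van den Dries, J. van der Hoeven, \emph{Asymptotic differential algebra and model theory of transseries}, Ann. of Math. Stud. 195 (2017).
\bibitem{BS} A. Belotto da Silva, C. Spicer, \emph{On log canonical locally free foliations: local characterisation and relative resolution}, arXiv:2612.13506.
\bibitem{BP} F. Bogomolov, T. Pantev, \emph{Weak Hironaka theorem}, Math. Res. Lett. 3 (1996).
\bibitem{Can} F. Cano, \emph{Reduction of the singularities of codimension one singular foliations in dimension three}, Ann. of Math. 160 (2004).
\bibitem{CC} F. Cano, D. Cerveau, \emph{Desingularization of nondicritical holomorphic foliations and existence of separatrices}, Acta Math. 169 (1992).
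\bibitem{CF} F. Cano, M. Fern\'andez-Duque, \emph{Truncated local uniformization of formal integrable differential forms}, arXiv:1808.09067.
\bibitem{CRS} F. Cano, C. Roche, M. Spivakovsky, \emph{Reduction of singularities of three-dimensional line foliations}, arXiv:1009.1348.
\bibitem{CS} P. Cascini, C. Spicer, \emph{Recent progress on the Minimal Model Program for foliations}, arXiv:2604.09027.
\bibitem{DL} A. A. Diaw, F. Loray, \emph{Pairs of foliations and Mattei--Moussu's theorem}, arXiv:2008.00719.
\bibitem{FD} M. Fern\'andez-Duque, \emph{Local uniformization of codimension one foliations}, arXiv:1611.08730.
\bibitem{GHX} B. Guo, L. Hou, S.-Y. Xie, \emph{Entire curves on surfaces of log general type}, arXiv:2612.24584.
\bibitem{HL} E. Hrushovski, F. Loeser, \emph{Non-archimedean tame topology and stably dominated types}, Ann. of Math. Stud. 192 (2016).
\bibitem{IT} L. Illusie, M. Temkin, \emph{Expos\'e VIII. Gabber's modification theorem (absolute case)}, Ast\'erisque 363--364 (2014).
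\bibitem{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem{Ked} K. S. Kedlaya, \emph{Good formal structures for flat meromorphic connections, II: excellent schemes}, J. Amer. Math. Soc. 24 (2011).
\bibitem{MP} M. McQuillan, D. Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. 95 (2013).
\bibitem{MB} L. Moret-Bailly, \emph{A henselian preparation theorem}, Israel J. Math. 257 (2023).
\bibitem{MN} M. Musta\c t\u a, J. Nicaise, \emph{Weight functions on non-archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015).
\bibitem{Pan} D. Panazzolo, \emph{Resolution of singularities of real-analytic vector fields in dimension three}, Acta Math. 197 (2006).
\bibitem{Sei} A. Seidenberg, \emph{Reduction of singularities of the differential equation $A\,dy=B\,dx$}, Amer. J. Math. 90 (1968).
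\bibitem{Tem} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Springer (2016).
\end{thebibliography}

\end{document}
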